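\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\title{H\"older Estimates for $p$-Laplace Systems\\ at Corners and Material Junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Systems of $p$-Laplace type are studied in domains with corners, edges and cracks, with coefficients that jump across interfaces. Their solutions are shown to be H\"older continuous up to the boundary and at all junctions, in every dimension $n$ and for every $1<p<n$. The boundary conditions may be of Dirichlet, Neumann or mixed type. The angles, the number of materials, and the size and ordering of the jumps are unrestricted. The proof combines comparison with homogeneous extensions and a count of the scales at which the geometry is not conical. An $L^q$-estimate for the time derivative carries the result over to the parabolic system in an explicit range, which includes all $2<p<n\le 46$.
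\end{abstract}

\section{Introduction}

This paper concerns the continuity of solutions $u:\Omega\subset\R^n\to\R^N$ of
\begin{equation}\label{model}
-\dv\big(k(x)|Du|^{p-2}Du\big)=f
\end{equation}
in composite bodies. In the model situation, $\Omega$ is a polyhedron divided into finitely many polyhedra, and $k$ is a positive constant in each of them. We take $1<p<n$, since continuity is classical for $p\ge n$.

When $N=1$ or $p=2$, De Giorgi's theory gives H\"older continuity for any measurable $k$ bounded between positive constants. When $N>1$ and $p\ne2$, truncation still shows that $u$ is bounded \cite{Meier}. It does not directly reduce the oscillation, because the weight $|Du|^{p-2}$ in the equation for one component depends on all the others. The regularity theory has therefore mostly gone through the gradient. This began with Uhlenbeck \cite{Uhl} and, for the evolution, with DiBenedetto and Friedman \cite{DF}. Boundary estimates for the gradient are in \cite{Ham,CM,BCDS} and the recent preprint \cite{Bdry}. They require a regular coefficient and a boundary that is sufficiently smooth or convex. At a reentrant corner or a junction of materials the gradient is in general unbounded.

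For nonsmooth geometries, Savar\'e \cite{Sav}, Ebmeyer and Frehse \cite{EF}, and Knees \cite{Knees} obtained fractional differentiability of $Du$. Mixed boundary conditions and junctions require additional geometric or monotonicity hypotheses in that approach. The resulting integrability exponent of $Du$ is about $np/(n-1)$, which yields continuity for $p>n-1$. To our knowledge, continuity at arbitrary corners and junctions has remained open for smaller $p\ne 2$, even in the model situation.

We prove it for all $n$ and $p$ in Theorem \ref{main}. The theorem covers curved polyhedra, semialgebraic domains, cracks and touching inclusions. It applies to convex integrands that are isotropic in the space variables, so no maximum principle is needed. Different materials may obey different laws with the same growth exponent. The H\"older exponent does not depend on the shape or the number of the interfaces. Theorem \ref{para} treats the parabolic system when
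\begin{equation}\label{range}
n<\frac{2p^2}{(\sqrt{p-1}-1)^2}.
\end{equation}
For $p\neq2$, this holds for all $p>1$ if $n=2$, for $p\ge1.03$ if $n=3$, and for $p\ge3/2$ if $n\le46$.

The proof rests on two facts. In a conical geometry, comparison with a homogeneous extension of small positive degree makes the energy decay faster than $r^{n-p}$. In the geometries above, the number of dyadic scales that are far from conical is bounded, uniformly in the center of the ball. The comparison device is due to Almgren, who used it for multiple-valued functions; see \cite{DS}. Bul\'{\i}\v{c}ek, Frehse and Steinhauer \cite{BF,BFS} obtained H\"older estimates for a related class of integrands from inner variations and weighted identities, and theirs is the closest earlier work. The counting of scales follows an idea of Cheeger and Naber \cite{CN}. We apply it to the geometry, where it is related to Kr\'al's cyclic variation \cite{Kral}.

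Two questions are not settled here. We do not treat \eqref{model} in an arbitrary Lipschitz domain or with an arbitrary measurable $k$. We also do not know whether \eqref{range} can be removed. For our full class of integrands, Proposition \ref{example} shows that the hypothesis on scales cannot be dropped.

Section \ref{back} fixes the setting. Section \ref{decay} proves the decay of energy at a conical scale, and section \ref{ell} deduces the elliptic theorem. Section \ref{time} estimates the time derivative and proves the parabolic theorem. The geometric examples are verified in the Appendix.

\section{Background}\label{back}

Throughout, $n\ge2$, $N\ge1$ and $1<p<n$. We write $B_r=B_r(0)$, and $[u]_\alpha$ denotes the H\"older seminorm on $\overline\Omega$.

\subsection{Integrands}
Fix $\nu\in(0,1]$ and a continuous nondecreasing function $\varpi$ with $\varpi(0)=0$. Let $\I$ be the set of convex $C^1$ functions $H$ on $\R^{N\times n}$ such that
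\begin{gather*}
H(t\xi Q)=t^pH(\xi)\quad(t\ge0,\ Q\in O(n)),\qquad \nu|\xi|^p\le H(\xi)\le\nu^{-1}|\xi|^p,\\
|DH(\xi)-DH(\xi')|\le\varpi(|\xi-\xi'|)\qquad(|\xi|,|\xi'|\le1).
\end{gather*}
With the distance $\max_{|\xi|=1}|H-H'|$, the set $\I$ is compact. Examples are $k|\xi|^p$, the Schatten energy $\operatorname{tr}(\xi^T\xi)^{p/2}$, and $(\operatorname{tr}\xi^TA\xi)^{p/2}$ with $A$ symmetric positive definite.

We fix a measurable map $F:\R^n\to\I$, written $F(x,\xi)$. We also fix a Carath\'eodory integrand $W$ such that for every $\eps>0$ there is $c_\eps$ with
\begin{equation}\label{asym}
|W(x,\xi)-F(x,\xi)|\le\eps|\xi|^p+c_\eps .
\end{equation}
Thus $W=F$ and $W=k(x)(1+|\xi|^2)^{p/2}$ are both allowed.

\begin{lemma}\label{refl}
Let $H\in\I$, $|e|=1$, $b\in\R^N$ and $0<\tau\le1$. For $\xi_\top=\xi(I-e\otimes e)$,
\[
H(\xi_\top)\le H(\xi),\qquad
H(\xi_\top+\tau b\otimes e)\le H(\xi_\top)+\tau\varpi(\tau)(|\xi_\top|+|b|)^p .
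\]
\end{lemma}
\begin{proof}
Taking $Q=I-2e\otimes e$ shows that the convex function $t\mapsto H(\xi_\top+tb\otimes e)$ is even. It is therefore minimal at $t=0$, and the choice $b=\xi e$ gives the first inequality. For the second, assume $|\xi_\top|+|b|=1$ by homogeneity. The derivative vanishes at $t=0$, so it is at most $\varpi(\tau)$ on $[0,\tau]$.
\end{proof}

\subsection{Boundary conditions}
We treat two cases together. In each, $E$ is the closed set on which $u$ is prescribed, and $U$ is the set over which the energy is integrated.
\begin{itemize}
\item[(D)] $\Omega$ is a bounded open set, $E=\R^n\setminus\Omega$, $U=\R^n$, and $X=W_0^{1,p}(\Omega;\R^N)$. Elements of $X$ are extended by zero.
\item[(M)] $\Omega$ is a bounded Lipschitz domain, $E\subset\partial\Omega$ is closed and possibly empty, and $U=\Omega$. The space $X$ is the closure of $C_c^\infty(\R^n\setminus E;\R^N)$ in $W^{1,p}(\Omega;\R^N)$.
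\end{itemize}
Put $d(x)=\dist(x,E)$, with $d=\infty$ if $E$ is empty. We always assume that $E$ is \emph{thick}:
\begin{equation}\label{thick}
\operatorname{cap}_p\big(E\cap\overline B_r(z),B_{2r}(z)\big)\ge c_0r^{n-p}\qquad(z\in E,\ 0<r\le1).
\end{equation}
This holds if $E\cap B_r(z)$ has $(n-1)$-dimensional Hausdorff content at least $cr^{n-1}$. In particular, it holds for unions of closed faces and for planar cracks bounded by polygons.

We use two known consequences of \eqref{thick}. For $\phi\in W_0^{1,p}(\R^n\setminus E)$, Maz'ya's inequality (see \cite{KK}) gives
\begin{equation}\label{poin}
\int_{B_r(z)}|\phi|^p\le C_0r^p\int_{B_r(z)}|D\phi|^p\qquad(z\in E,\ 0<r\le1),
\end{equation}
with $C_0=C_0(n,N,p,c_0)$. If $\phi$ is also supported in a fixed large ball $B$, then
\begin{equation}\label{hardy}
\int\frac{|\phi|^p}{d^p}\le C\int|D\phi|^p .
\end{equation}
This is Lewis's Hardy inequality \cite{Lewis} for the open set $B\setminus E$, whose complement satisfies a bound of the form \eqref{thick} for all radii. Finiteness of such an integral includes the statement that $\phi=0$ a.e.\ on $\{d=0\}$.

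In case (M) there are $r_0,L>0$ with the following property. For $x\in\overline\Omega$, the set $\Omega$ agrees in $B_{r_0}(x)$ with $\{y_n>\psi(y')\}$, in one of finitely many coordinate systems, where $\psi$ is $L$-Lipschitz. The reflection $R(y)=(y',2\psi(y')-y_n)$ fixes the graph and is $\Lambda$-bi-Lipschitz, with $\Lambda=1+2L$. Extend $v\in X$ by $\tilde v=v\circ R$ below the graph. Then
\begin{equation}\label{ext}
\int_{B_r(x)}|D\tilde v|^p\le C\int_{U\cap B_{\Lambda r}(x)}|Dv|^p\qquad(\Lambda r\le r_0).
\end{equation}
Reflection preserves vanishing near $E$. By density, \eqref{poin} and \eqref{hardy} apply to the product of $\tilde v$ with a cut-off function. In case (D) we put $L=0$, $\Lambda=1$ and $\tilde v=v$.

\subsection{Conical scales}
For $x\in\overline\Omega$ and $0<r\le1$, define the rescaled data on $B_1$ by
\[
P_{x,r}(y)=\Big(F(x+ry),\ \chi_U(x+ry),\ \min\{1,d(x+ry)/r\}\Big).
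\]
Their failure to be conical is measured by
\[
\omega(x,r)=\sup_{1/2\le\lambda\le1}\|P_{x,\lambda r}-P_{x,r}\|_{L^1(B_1)}.
\]

\begin{definition}\label{tame}
The data $(F,U,E)$ are \emph{tame} if the following hold.
\begin{itemize}
\item[(i)] If $x_j\in\overline\Omega$ and $r_j\to0$, then $F(x_j+r_j\,\cdot)$ has a subsequence that converges in $L^1(B_1;\I)$.
\item[(ii)] For every $\eps>0$ there is $m(\eps)$ such that, for every $x\in\overline\Omega$, at most $m(\eps)$ integers $i\ge0$ satisfy $\omega(x,2^{-i})>\eps$.
\end{itemize}
\end{definition}

Call a set a \emph{piece} if it has the form $\Phi(S)$, where $\Phi$ is a $C^1$ diffeomorphism of $\R^n$ and $S$ is semialgebraic, convex, or the complement of a convex set.

\begin{proposition}\label{pieces}
Let $A_1,\dots,A_J$ be a partition of $\R^n$, and let $F=F_i$ on $A_i$ with $F_i:\R^n\to\I$ continuous. Suppose that $U$ and the $A_i$ are finite Boolean combinations of pieces, and that $E$ is a finite union of closed pieces. Then the data are tame. It is enough that the data have this form near each point of $\overline\Omega$.
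\end{proposition}

We postpone the proof to the Appendix.

\section{Energy decay at a conical scale}\label{decay}

For $v\in X$ put
\[
\E(x,r)=\int_{U\cap B_r(x)}F(y,Dv)\,dy .
\]
The following lemma is the main step.

\begin{lemma}\label{step}
There are $\alpha_0\in(0,1)$ and $\varrho\in\{2^{-l}:l\ge1\}$, depending only on $n,N,p,\nu,\varpi,c_0,L$, with the following property. If the data are tame, then there is $\eps_0>0$ such that
\begin{equation}\label{stepineq}
\E(x,\varrho r)\le\varrho^{\,n-p+p\alpha_0}\,\E(x,r)
\end{equation}
whenever $x\in\overline\Omega$, $r\le\eps_0$, $\omega(x,r)\le\eps_0$, and $v\in X$ satisfies
\begin{equation}\label{almost}
\E(x,r)\le\int_{U\cap B_r(x)}\Big(F(y,Dw)+\eps_0|Dv|^p+\eps_0|Dw|^p\Big)dy
\end{equation}
for all $w\in X$ with $w=v$ outside $B_r(x)$.
\end{lemma}

\begin{proof}
Put $\theta=1/(2\Lambda)$. The numbers $\alpha_0$ and $\varrho<\theta$ are specified in Step 5, in terms of the listed parameters only. Suppose that the assertion fails for a sequence $\eps_0\to0$, with centers $x_j$ and radii $r_j$.

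Rescale $B_{r_j}(x_j)$ to $B_1$. Denote the rescaled objects by $F_j,U_j,E_j,v_j$, and let $d_j=\dist(\cdot,E_j)$. Since \eqref{almost} is homogeneous, we may normalize so that
\begin{equation}\label{norm}
\int_{U_j\cap B_1}F_j(y,Dv_j)=1,\qquad
\int_{U_j\cap B_\varrho}F_j(y,Dv_j)>\varrho^{\,n-p+p\alpha_0}.
\end{equation}
We pass to subsequences without comment.

\textbf{Step 1. The limiting geometry.}
By Definition \ref{tame}(i), $F_j\to F_\infty$ in $L^1(B_1;\I)$ and a.e. By the Arzel\`a--Ascoli theorem, $\min\{1,d_j\}\to\delta$ uniformly on $B_1$. Likewise $\chi_{U_j}$ converges a.e.\ in $B_1$ to the indicator of the whole space or of an $L$-Lipschitz epigraph.

Since $\omega(x_j,r_j)\to0$, the limits of $F_j$ and $\chi_{U_j}$ are homogeneous of degree zero. Thus $\chi_{U_j}\to\chi_\Gamma$, where $\Gamma$ is $\R^n$ or the epigraph of a $1$-homogeneous $L$-Lipschitz function. Moreover,
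\[
\delta(y)=\min\{1,\delta(\lambda y)/\lambda\}\qquad(y\in B_1,\ 1/2\le\lambda\le1).
\]
At $y=0$ this forces $\delta(0)\in\{0,1\}$, which leaves two cases.
\begin{itemize}
\item \emph{Free case:} $\delta(0)=1$. Iterating the identity gives $\delta\equiv1$.
\item \emph{Clamped case:} $\delta(0)=0$. Then $\delta(y)\le|y|<1$, so $\delta$ is $1$-homogeneous, and we extend it as such to $\R^n$. It is the distance to the closed cone $Z=\{\delta=0\}$. There are points $z_j\in E_j$ with $z_j\to0$. In case (M) we have $Z\subset\partial\Gamma$.
\end{itemize}

\textbf{Step 2. The limiting function.}
Let $b_j=0$ in the clamped case. In the free case let $b_j$ be the mean of $\tilde v_j$ over $B_{2\theta}$. By \eqref{ext} and Poincar\'e's inequality, together with \eqref{poin} on $B_\theta(z_j)$ in the clamped case, $\tilde v_j-b_j$ is bounded in $W^{1,p}(B_{2\theta})$. Let $v$ be its weak limit. The convergence is strong in $L^p$.

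Define
\[
\V=\{w\in W^{1,p}_{\rm loc}(B_{2\theta};\R^N):\ |w|/\delta\in L^p_{\rm loc}(B_{2\theta})\}.
\]
Then $v\in\V$. This is trivial in the free case. In the clamped case it follows from \eqref{hardy} and Fatou's lemma.

Let $\beta$ be smooth, with $0\le\beta\le1$, $\beta=0$ on $[0,1]$ and $\beta=1$ on $[2,\infty)$. For $w\in\V$ put $w^\kappa=\beta(\delta/\kappa)w$. Since
\[
|D(w-w^\kappa)|\le C\big(|Dw|+|w|/\delta\big)\chi_{\{\delta\le2\kappa\}},
\]
we have $w^\kappa\to w$ in $W^{1,p}_{\rm loc}$ as $\kappa\to0$. For fixed $\kappa$ and large $j$, the function $w^\kappa$ vanishes near $E_j$. In the clamped case, apply \eqref{poin} to $w^\kappa$ on $B_\theta(z_j)$, and let $j\to\infty$ and then $\kappa\to0$. This gives
\begin{equation}\label{limpoin}
\int_{B_\theta}|w|^p\le C_0\theta^p\int_{B_\theta}|Dw|^p\qquad(w\in\V).
\end{equation}

Let $\mu$ be the weak limit in $B_1$ of the measures $\chi_{U_j}F_j(y,Dv_j)\,dy$, and put $M(\rho)=\mu(\overline B_\rho)$. By Egorov's theorem, $\chi_{U_j}F_j\to\chi_\Gamma F_\infty$ uniformly outside a set of arbitrarily small measure. Convexity and weak lower semicontinuity then give $\int_{A\cap\Gamma}F_\infty(y,Dv)\le\mu(\overline A)$ for every annulus $A\Subset B_{2\theta}$ centered at $0$. Hence, with $S_\rho=\Gamma\cap\partial B_\rho$,
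\begin{equation}\label{lsc}
M'(\rho)\ge\int_{S_\rho}F_\infty(y,Dv)\qquad\text{for a.e. }\rho<\theta .
\end{equation}

\textbf{Step 3. Comparison in the limit.}
Let $\rho<\theta$ satisfy $\mu(\partial B_\rho)=0$. We claim that
\begin{equation}\label{comp}
M(\rho)\le\int_{\Gamma\cap B_\rho}F_\infty(y,Dw)\qquad\text{if $w\in\V$ and $w=v$ outside $B_\rho$.}
\end{equation}
Take $\rho<\rho'<\theta$ and $A=B_{\rho'}\setminus B_\rho$. Choose $\eta\in C_c^\infty(B_{\rho'})$ with $0\le\eta\le1$ and $\eta=1$ on $B_\rho$. For large $j$, the function
\[
w_j=\eta(w^\kappa+b_j)+(1-\eta)v_j
\]
is admissible in the rescaled inequality \eqref{almost}, because $\eta(w^\kappa+b_j)$ vanishes near $E_j$. Its energy is bounded as $j\to\infty$. Cancelling the common part outside $B_{\rho'}$, we get
\begin{align*}
\int_{U_j\cap B_{\rho'}}F_j(y,Dv_j)\le{}&\int_{U_j\cap B_\rho}F_j(y,Dw^\kappa)+o(1)\\
&+C\int_{U_j\cap A}\Big(|Dv_j|^p+|Dw^\kappa|^p+|D\eta|^p|w^\kappa+b_j-v_j|^p\Big).
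\end{align*}
Let $j\to\infty$ and then $\kappa\to0$. Since $w=v$ in $A$, the term containing $D\eta$ disappears, and
\[
M(\rho)\le\int_{\Gamma\cap B_\rho}F_\infty(y,Dw)+C\mu(\overline A)+C\int_A|Dv|^p .
\]
Letting $\rho'\downarrow\rho$ proves \eqref{comp}.

\textbf{Step 4. A Poincar\'e inequality on spheres.}
For a.e.\ $\rho<\theta$, the restriction of $v$ to $\partial B_\rho$ belongs to $W^{1,p}$ and $|v|/\delta\in L^p(\partial B_\rho)$. Fix such a radius. Put $e=y/|y|$ and $D_\top v=Dv(I-e\otimes e)$. We claim that
\begin{equation}\label{sph}
\int_{S_\rho}|v-b|^p\le C_1\rho^p\int_{S_\rho}|D_\top v|^p
\end{equation}
for some $b\in\R^N$, with $b=0$ in the clamped case and $C_1=C_1(n,N,p,c_0,L)$.

Let $h(y)=v(\rho e)$ on $\Gamma$. If $\Gamma\ne\R^n$, extend $h$ by the reflection $R$ across $\partial\Gamma$. Because $p<n$, we have $h\in W^{1,p}_{\rm loc}(\R^n)$, and polar coordinates give
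\[
\int_{B_\theta}|Dh|^p\le C\theta^{n-p}\rho^{p+1-n}\int_{S_\rho}|D_\top v|^p,\qquad
\int_{\Gamma\cap B_\theta}|h-b|^p=\frac{\theta^n}{n}\rho^{1-n}\int_{S_\rho}|v-b|^p .
\]
In the free case, let $b$ be the mean of $h$ over $B_\theta$ and use Poincar\'e's inequality. In the clamped case, $|h|/\delta$ is locally $p$-integrable on $\overline\Gamma$, by homogeneity and $p<n$. If a reflection is used, then $R$ fixes $Z$, so $\delta(Ry)\le\Lambda\delta(y)$. Thus $h\in\V$, and \eqref{limpoin} applies. This proves \eqref{sph}.

\textbf{Step 5. The homogeneous competitor.}
For $0<\tau<1$ define
\[
w(y)=b+(|y|/\rho)^\tau\big(v(\rho e)-b\big)\quad\text{in }B_\rho,\qquad w=v\quad\text{outside }B_\rho .
\]
Then $w\in\V$. Since $F_\infty$ is homogeneous of degree zero in $y$ and $\Gamma$ is a cone, \eqref{comp} yields
\[
M(\rho)\le\frac{\rho}{n-p+p\tau}\int_{S_\rho}F_\infty\Big(y,\ D_\top v+\tau\,\frac{v-b}{\rho}\otimes e\Big).
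\]
Apply Lemma \ref{refl}, \eqref{sph} and \eqref{lsc}. With $C_2=2^p(1+C_1)/\nu$ we obtain
\[
M(\rho)\le\frac{1+C_2\tau\varpi(\tau)}{n-p+p\tau}\,\rho M'(\rho)\qquad\text{for a.e. }\rho<\theta .
\]
The gain $p\tau$ is of first order in $\tau$, while the loss is $o(\tau)$. Fix $\tau$ with $(n-p)C_2\varpi(\tau)<p$, and define $\alpha_0\in(0,1)$ by
\[
n-p+2p\alpha_0=\frac{n-p+p\tau}{1+C_2\tau\varpi(\tau)}.
\]
Then fix $\varrho=2^{-l}<\theta$ so small that $(\varrho/\theta)^{n-p+2p\alpha_0}<\varrho^{\,n-p+p\alpha_0}$. These choices do not depend on the sequence.

By \eqref{norm}, $M(\theta)\le1$ and $M(\varrho)\ge\varrho^{\,n-p+p\alpha_0}$. On the other hand, $\log M$ is nondecreasing on $[\varrho,\theta]$, so the differential inequality integrates to
\[
M(\varrho)\le(\varrho/\theta)^{n-p+2p\alpha_0}M(\theta)<\varrho^{\,n-p+p\alpha_0}.
\]
This is a contradiction.
\end{proof}

\section{H\"older estimates for the elliptic problem}\label{ell}

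We now iterate Lemma \ref{step}. Each scale that is not conical costs only a fixed factor.

\begin{theorem}\label{main}
In case {\rm(D)} or {\rm(M)}, let $E$ be thick and let the data be tame. Let $f\in L^q(\Omega;\R^N)$ with $q>n/p$, and $g\in W^{1,s}(\R^n;\R^N)$ with $s>n$. Suppose that $u\in g+X$ minimizes
\[
\int_\Omega\big(W(x,Du)-f\cdot u\big)\,dx
\]
over $g+X$. Then $u\in C^{0,\alpha}(\overline\Omega;\R^N)$, where
\[
\alpha=\min\Big\{\alpha_0,\ 1-\frac ns,\ \frac{p-n/q}{p-1}\Big\}
\]
and $\alpha_0$ is given by Lemma \ref{step}. More precisely, put
\[
K=\|Du\|_{L^p(\Omega)}+\|Dg\|_{L^s}+\|f\|_{L^q}^{1/(p-1)}+1.
\]
Then, for $x\in\overline\Omega$ and $0<r\le1$,
\begin{equation}\label{morrey}
\int_{\Omega\cap B_r(x)}|Du|^p\le CK^pr^{n-p+p\alpha},\qquad [u]_\alpha\le CK .
\end{equation}
The constant $C$ is independent of $u$, $f$ and $g$. If $W=F$, the term $1$ in $K$ may be omitted.
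\end{theorem}

\begin{proof}
Put $v=u-g\in X$ and $\gamma=n-p+p\alpha$. Let $B=B_r(x)$ with $r$ small, and let $w\in X$ equal $v$ outside $B$.

Sobolev's inequality gives $\|v-w\|_{L^{p^*}}\le C\|D(v-w)\|_{L^p}$, where $p^*=np/(n-p)$. In case (M) the lower order term is absorbed because $r$ is small. Since $q>n/p\ge(p^*)'$, the inequalities of H\"older and Young give, for any $\eps>0$,
\[
\Big|\int_\Omega f\cdot(v-w)\Big|\le\eps\int_{U\cap B}\big(|Dv|^p+|Dw|^p\big)+C_\eps\|f\|_{L^q}^{p'}\,r^{\,n+p'(1-n/q)} .
\]
By \eqref{asym} and the properties of $\I$,
\[
|W(y,\xi+Dg)-F(y,\xi)|\le\eps|\xi|^p+C_\eps(|Dg|^p+1),
\]
where the term $1$ is absent if $W=F$. Also $\int_B|Dg|^p\le C\|Dg\|_{L^s}^pr^{n-pn/s}$.

Compare $u$ with $g+w$ and take $\eps=\eps_0/4$. By the choice of $\alpha$,
\[
\E(x,r)\le\int_{U\cap B}\Big(F(y,Dw)+\frac{\eps_0}2|Dv|^p+\frac{\eps_0}2|Dw|^p\Big)+CK^pr^\gamma .
\]
As $\int_{U\cap B}|Dv|^p\ge\nu\E(x,r)$, there is $C_3$ such that \eqref{almost} holds whenever $\E(x,r)\ge C_3K^pr^\gamma$.

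Fix a sufficiently small dyadic radius $r_*\le\eps_0$. Put $r_k=\varrho^kr_*$ and $Y_k=r_k^{-\gamma}\E(x,r_k)$. For every $k$ we have $Y_{k+1}\le\varrho^{-n}Y_k$. If $\omega(x,r_k)\le\eps_0$ and $Y_k\ge C_3K^p$, then Lemma \ref{step} gives $Y_{k+1}\le Y_k$. Therefore
\[
Y_{k+1}\le\max\{Y_k,\ \varrho^{-n}C_3K^p\}
\]
for all but at most $m(\eps_0)$ indices $k$. It follows that
\[
Y_k\le\varrho^{-n\,m(\eps_0)}\max\{Y_0,\ \varrho^{-n}C_3K^p\}\le CK^p\qquad(k\ge0),
\]
uniformly in $x\in\overline\Omega$. This proves the first estimate in \eqref{morrey} for $v$, and hence for $u$. The second follows from \eqref{ext}, Morrey's Dirichlet growth theorem applied to $\tilde v$, and the bound $[g]_\alpha\le C\|Dg\|_{L^s}$.
\end{proof}

Weak solutions of convex variational problems are minimizers. Combining Theorem \ref{main} with Proposition \ref{pieces} settles the model problem.

\begin{corollary}
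Let $\Omega$ be a bounded Lipschitz polyhedron, divided into finitely many polyhedra, and let $k$ be a positive constant in each of them. Let $f$ be bounded. Prescribe Lipschitz Dirichlet data on any union of closed faces of this subdivision that lie in $\partial\Omega$, and the homogeneous Neumann condition on the rest of $\partial\Omega$. Then every weak solution of \eqref{model} is H\"older continuous on $\overline\Omega$, for all $n$, $N$ and $1<p<n$.
\end{corollary}

Isotropy cannot be omitted from Theorem \ref{main}: De Giorgi's discontinuous solution \cite{DG} has coefficients that are homogeneous of degree zero and smooth away from the origin. The next example shows that condition (ii) of Definition \ref{tame} cannot be omitted either.

\begin{proposition}\label{example}
Let $p=2$, $n\ge7$, $N=3n$ and $\Omega=B_1$. For suitable $\nu$ and $\varpi$ there is $F:\R^n\to\I$, smooth away from $0$ and satisfying Definition \ref{tame}{\rm(i)}, for which a minimizer with smooth Dirichlet data and $f=0$ is discontinuous.
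\end{proposition}

\begin{proof}
In $\R^3$ take the moving frame $e_1(t)=(\cos t,\sin t,0)$, $e_2=e_1'$, $e_3=(0,0,1)$. Put $b=(n-2)/2$ and $a=n-1-(n-2)b$, and define
\[
h=e_1+e_3,\qquad y=ae_1+be_2+(1-a)e_3,\qquad z=\frac{y'+(n-2)y}{n-1}.
\]
Then
\[
\begin{pmatrix}y\cdot h'&y\cdot h\\ z\cdot h'&z\cdot h\end{pmatrix}
=\begin{pmatrix}b&1\\1&b/(n-1)\end{pmatrix}.
\]
This matrix is positive definite, because $b^2>n-1$ for $n\ge7$. Hence there is a symmetric positive definite $A(t)$, constant in the moving frame, with $Ah'=y$ and $Ah=z$. Indeed, in the basis $h',h,e_3$ these relations prescribe all entries of the bilinear form except the last diagonal one, which we take large.

Regard $u$ as $n$ vectors $u^1,\dots,u^n$ in $\R^3$, and put
\[
F(x,Du)=\sum_{i,l=1}^nA(\log|x|)\,\partial_iu^l\cdot\partial_iu^l,\qquad u^l(x)=h(\log|x|)\frac{x_l}{|x|}.
\]
Away from the origin, the Euler--Lagrange system reduces to $(Ah')'+(n-2)Ah'=(n-1)Ah$, which is the definition of $z$. Since $|Du|\le C/|x|$, the map $u$ is a weak solution in $W^{1,2}(B_1)$, and so it is a minimizer. It is odd and $|u|=\sqrt2$, so it is discontinuous at $0$.

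To check (i), suppose first that $x_j/r_j$ is bounded. Pass to a subsequence along which it converges and $\log r_j$ converges modulo $2\pi$. Then the rescaled integrands converge a.e. If instead $|x_j|/r_j\to\infty$, their oscillation on $B_1$ tends to zero.
\end{proof}

\section{Estimates for the time derivative and the parabolic problem}\label{time}

Let $p\ne2$ and $F(x,\xi)=k(x)|\xi|^p/p$. We consider
\begin{equation}\label{flow}
u_t=\dv\big(k(x)|Du|^{p-2}Du\big),\qquad u(t)\in X\ \ (t>0),\qquad u(0)=u_0\in L^2(\Omega;\R^N).
\end{equation}
This is the gradient flow in $L^2$ of the convex, lower semicontinuous functional $\int_\Omega F(x,Du)$ with domain $X\cap L^2$. By \cite[Ch.~III]{Brezis}, it has a unique solution $u\in C([0,\infty);L^2)$ that is locally Lipschitz on $(0,\infty)$. The right derivative $u_t$ exists in $L^2$ at every $t>0$, and
\begin{equation}\label{weak}
\int_\Omega\big(u_t\cdot\phi+k|Du|^{p-2}Du:D\phi\big)=0\qquad(\phi\in X\cap L^2).
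\end{equation}
Set
\[
q_*=\frac{2p}{(\sqrt{p-1}-1)^2}>2 .
\]

The next lemma combines an angle condition, of the kind known from $L^q$-dissipativity of linear systems \cite{CiM}, with the scaling argument of B\'enilan and Crandall \cite{BC}.

\begin{lemma}\label{ut}
If $2\le q\le q_*$ and $u_0\in L^q$, then for all $t>0$,
\[
\|u(t)\|_{L^q}\le\|u_0\|_{L^q},\qquad \|u_t(t)\|_{L^q}\le\frac{2\|u_0\|_{L^q}}{|p-2|\,t}.
\]
\end{lemma}

\begin{proof}
We first show that the flow is a contraction in $L^q$. Let $u,\bar u$ be solutions and put $w=u-\bar u$. For $l>0$ define
\[
h_l(\sigma)=\Big(\frac{\sigma^2}{1+\sigma^2/l}\Big)^{(q-2)/2},\qquad \Psi_l(w)=h_l(|w|)w .
\]
The map $\Psi_l$ is $C^1$ and Lipschitz, so $\Psi_l(w)\in X\cap L^2$. Since $0\le\sigma h_l'\le(q-2)h_l$, the matrix $D\Psi_l$ is symmetric with eigenvalues in $[h_l,(q-1)h_l]$. Hence
\[
D(\Psi_l(w))=c_1(I+T_1)Dw,\qquad c_1\ge0,\quad\|T_1\|\le\frac{q-2}{q}.
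\]
The derivative of $\xi\mapsto|\xi|^{p-2}\xi$ is symmetric, with eigenvalues $|\xi|^{p-2}$ and $(p-1)|\xi|^{p-2}$. Integrating it along a segment gives, where $Dw\neq0$,
\[
|Du|^{p-2}Du-|D\bar u|^{p-2}D\bar u=c_2(I+T_2)Dw,\qquad c_2\ge0,\quad\|T_2\|\le\frac{|p-2|}{p}.
\]
The angle between $Dw$ and $(I+T_i)Dw$ is at most $\arcsin\|T_i\|$. The condition $q\le q_*$ is equivalent to
\[
\Big(\frac{q-2}q\Big)^2+\Big(\frac{p-2}p\Big)^2\le1,
\]
so the two angles add up to at most $\pi/2$. The two matrices above therefore have a nonnegative inner product.

Subtract the identities \eqref{weak} for $u$ and $\bar u$, and take $\phi=\Psi_l(w)$. We find that $\int_\Omega\int_0^{|w|}h_l(\sigma)\sigma\,d\sigma\,dx$ is nonincreasing in time. Letting $l\to\infty$ gives $\|w(t)\|_{L^q}\le\|w(0)\|_{L^q}$. The choice $\bar u=0$ proves the first estimate.

For $\lambda>1$, the function $\lambda^{1/(p-2)}u(\lambda t)$ is the solution with initial value $\lambda^{1/(p-2)}u_0$. The contraction property gives
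\[
\|u(\lambda t)-u(t)\|_{L^q}\le2\,|1-\lambda^{-1/(p-2)}|\,\|u_0\|_{L^q}.
\]
Divide by $(\lambda-1)t$, let $\lambda\downarrow1$, and use Fatou's lemma.
\end{proof}

Condition \eqref{range} says that $n/p<q_*$. It allows us to treat $u_t$ as a source term on each time slice.

\begin{theorem}\label{para}
Let $E$ be thick, let the data be tame, and assume \eqref{range}. Take $q\in[2,q_*]$ with $q>n/p$, and let $u_0\in L^q$. With $\alpha=\min\{\alpha_0,(p-n/q)/(p-1)\}$, the solution of \eqref{flow} satisfies
\begin{equation}\label{space}
[u(t)]_\alpha\le C\Big(\frac{\|u_0\|_{L^q}^2}{t}\Big)^{1/p}+C\Big(\frac{\|u_0\|_{L^q}}{t}\Big)^{1/(p-1)}\qquad(t>0).
\end{equation}
Moreover, $u$ is H\"older continuous on $\overline\Omega\times[t_0,\infty)$ for every $t_0>0$, with exponent $\alpha q/(\alpha q+n)$ in time.
\end{theorem}

\begin{proof}
Fix $t>0$. Taking $\phi=u(t)$ in \eqref{weak} and using Lemma \ref{ut}, we get $\|Du(t)\|_{L^p}^p\le C\|u_0\|_{L^q}^2/t$. Since $q\ge(p^*)'$, the identity \eqref{weak} extends by density to all $\phi\in X$. Thus $u(t)$ is a minimizer in the sense of Theorem \ref{main}, with $W=F$, $g=0$ and $f=-u_t(t)$. That theorem and Lemma \ref{ut} give \eqref{space}. Together with the $L^q$ bound, this also bounds $u$ for $t\ge t_0$.

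Let $t,t'\ge t_0$ with $|t-t'|\le1$. By Lemma \ref{ut}, $\|u(t)-u(t')\|_{L^q}\le C|t-t'|$. Average over $U\cap B_r(x)$, whose measure is at least $cr^n$, and use \eqref{space}. This gives
\[
|u(x,t)-u(x,t')|\le C\big(r^\alpha+r^{-n/q}|t-t'|\big)\qquad(0<r\le1),
\]
where $C$ now depends on $t_0$ and $u_0$. Choose $r=|t-t'|^{q/(\alpha q+n)}$.
\end{proof}

To check the ranges stated after \eqref{range}, put $\sigma=\sqrt{p-1}$. The right-hand side of \eqref{range} is $2\big((\sigma^2+1)/(\sigma-1)\big)^2$. For $p>2$ its minimum is $24+16\sqrt2>46$. On $1<p<2$ it increases from $2$, and it exceeds $3$ at $p=1.03$ and $52$ at $p=3/2$.

\appendix
\section{Appendix}

\begin{proof}[Proof of Proposition \ref{pieces}]
The function $P_{x,r}$ depends only on the data in $B_{2r}(x)$, and finitely many large scales do not affect Definition \ref{tame}. By compactness of $\overline\Omega$, tameness is therefore a local property. Boolean operations on indicators and minima of distances are Lipschitz operations, and the $F_i$ are uniformly continuous on bounded sets. So it suffices to consider one piece $A=\Phi(S)$ and the two families
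\[
\chi_A(x+ry)\qquad\text{and, if $A$ is closed,}\qquad\min\{1,\dist(x+ry,A)/r\}.
\]
We must prove property (ii) for both families and property (i) for the first.

\textbf{Step 1. Affine $\Phi$.}
We claim that, for fixed $x$ and $y$, both functions have total variation in $r$ bounded by a constant $V$ that depends only on $S$.

For the indicator, every line meets $A$ in a bounded number of intervals. For the distance, suppose first that $S$ is semialgebraic. The function is then semialgebraic in $r,x,y$ and the coefficients of $\Phi$. Hence it is monotone in $r$ on each of a uniformly bounded number of intervals \cite[Ch.~3]{vdD}.

If $A$ is convex, then $t\mapsto t\dist(x+y/t,A)$ is convex for $t>0$. If $A$ is the complement of an open convex set, this function is the positive part of a concave function. In either case there are at most two intervals of monotonicity. All values lie in $[0,1]$ after truncation, so the claim follows.

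Summing over the intervals $[2^{-i-1},2^{-i}]$ and integrating in $y$, we see that the contributions of $A$ to $\omega(x,2^{-i})$ have sum at most $2V|B_1|$. This proves (ii). The bound on intersections with lines also shows that the rescaled indicators are bounded in $BV(B_2)$. They are thus relatively compact in $L^1(B_2)$, uniformly over all affine $\Phi$, which proves (i).

\textbf{Step 2. General $\Phi$.}
Let $T_x$ be the affine Taylor polynomial of $\Phi$ at $\Phi^{-1}(x)$, and put $A^x=T_x(S)$. Then $A=\Theta_x(A^x)$ with $\Theta_x=\Phi\circ T_x^{-1}$. As $r\to0$, the maps
\[
y\mapsto\big(\Theta_x^{\pm1}(x+ry)-x\big)/r
\]
tend to the identity in $C^1$ on bounded sets, uniformly for $x\in\overline\Omega$.

Replacing $A$ by $A^x$ therefore changes the rescaled distance by $o(1)$, uniformly. It also changes the rescaled indicator by $o(1)$ in $L^1(B_1)$, because composition with these maps converges to the identity uniformly on compact subsets of $L^1(B_2)$. Step 1, applied to $A^x$, now gives (i) and (ii) for $A$.
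\end{proof}

\end{document}
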